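\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,times,microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mdframed,enumerate}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OT}{\mathrm{OT}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\epsilon}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\title{Relative-Error Algorithms for Semi-Discrete Optimal Transport}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper presents a $(1+\eps)$-approximation for \emph{semi-discrete optimal transport} that runs in time polynomial in the dimension. The task is to move a distribution on $\R^d$, accessed through the masses of axis-parallel boxes, onto $k$ given atoms, paying $\norm{x-y}^p$ per unit of mass. The best previous relative guarantee in this model needs $k\eps^{-O(d)}$ queries. For every fixed $p\ge1$, our algorithm makes $k\,\eps^{-\max\{2,p\}}\,\mathrm{poly}(d,\log\Delta)$ queries, where $\Delta$ is the grid resolution, and solves one discrete transport problem. It can also sample from a near-optimal coupling whose two marginals are exact.

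As a consequence, there is a fully polynomial randomized approximation scheme for the Wasserstein distance from a product distribution, a graphical model of bounded treewidth, or an acyclic join to an explicit distribution. Exact computation is $\#P$-hard for two atoms, and earlier guarantees in high dimension were additive. We also show a converse: for self-reducible families with weighted coordinates, such a scheme exists if and only if box masses can be computed exactly.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Fitting, testing or compressing a probabilistic model often requires comparing it with a finite list of points. The model is a distribution $\mu$ on $\R^d$ whose support is far too large to write down. The list is a distribution $\nu$ with \textbf{atoms} $Y=\{y_1,\dots,y_k\}$ and masses $\nu_1,\dots,\nu_k$. A \textbf{coupling} is a random pair $(x,y)$ with $x\sim\mu$ and $y\sim\nu$. For $p\ge1$, the \textbf{semi-discrete optimal transport} problem asks for
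\[
\opt=\min_{\text{couplings}}\E\norm{x-y}^p ,
\]
and $W_p(\mu,\nu)=\opt^{1/p}$ is the \textbf{Wasserstein distance}. We write $\OT(\alpha)$ for the same minimum with $\mu$ replaced by another distribution $\alpha$. The usual way to handle large $d$ is the following.

\begin{mdframed}
\noindent\textbf{The Sampling Approach:}
\begin{enumerate}
\item Draw independent points from $\mu$ and form their empirical distribution $\hat\mu$.
\item Compute $\OT(\hat\mu)$ with an algorithm for discrete transport.
\end{enumerate}
\end{mdframed}

The error of this approach is additive, and it scales with the diameter of the instance. However, $\opt$ can be exponentially smaller than that scale, and the estimate is then useless. This happens precisely when the model and the list agree well. The known algorithms that avoid this problem discretize space, and they pay a factor exponential in $d$. This leaves a basic question.

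\begin{mdframed}
\noindent\textbf{The Relative Error Question:}
\begin{enumerate}[A.]
\item Can semi-discrete transport be solved within a factor $1+\eps$ in time polynomial in $d$, $k$, $1/\eps$ and the bit length of the input?
\item What must we be able to compute about $\mu$ for this to be possible?
\end{enumerate}
\end{mdframed}

We work in the model of \cite{ARSY}. A \textbf{box} is a product of intervals, and a \textbf{box oracle} returns $\mu(B)$ for any box $B$. The norm satisfies $\norm{x}_\infty\le\norm{x}\le\kappa\norm{x}_\infty$, so $\kappa=d^{1/q}$ for the $\ell_q$ norm. We assume that $\mu$ lives on the grid $G=\{0,\dots,\Delta-1\}^d$, where $\Delta\ge2$ is a power of two. Continuous distributions are handled by rounding in Appendix~\ref{app:continuous}. The atoms are arbitrary points of $\R^d$. Throughout, $p$ is fixed, $r=\max\{2,p\}$, and hidden constants depend only on $p$.

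\head{Algorithms for Semi-Discrete Transport:}
Agarwal, Raghvendra, Shirzadian and Yao \cite{ARSY} give a $(1+\eps)$-approximation for $p=1$ with a box oracle. It runs in time $O(k\eps^{-3d-2}(\log^5k\log\log k+Q))$, where $Q$ is the time for one query. This is nearly linear in $k$ and independent of the resolution, but it is polynomial only in fixed dimension.

Ta\c{s}kesen, Shafieezadeh-Abadeh, Kuhn and Natarajan \cite{TSKN} study product distributions in high dimension. They prove that the problem is $\#P$-hard when $\mu$ is uniform on $\{0,1\}^d$ and $k=2$. On the positive side, they give an additive approximation for two atoms and squared Euclidean cost, in pseudo-polynomial time. To our knowledge, no polynomial-time relative approximation scheme was known for product distributions.

\head{Overview of Results:}
Our main theorem answers the first question. It reduces the semi-discrete problem to a discrete one whose size is linear in $k$. Arithmetic operations, random draws and queries are charged unit time.

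\begin{theorem}\label{thm:main}
Let $\mu$ be a distribution on $G$ given by a box oracle, let $\nu$ have $k$ atoms, and let $\eps\in(0,1)$. For some $n=O\big(k(\kappa d)^{pr}\eps^{-r}+kd\log\Delta\big)$ the following hold.
\begin{enumerate}[A.]
\item A randomized algorithm makes $O(nd\log\Delta)$ queries, runs in expected time $O(nd^2\log\Delta)$, and outputs a distribution $\hat\mu$ with at most $n$ atoms such that $\E\,|\OT(\hat\mu)-\opt|\le\eps\cdot\opt$.
\item Given a point $x$, one run of this algorithm and one solution of an $n\times k$ transport problem produce an atom $y$. If $x\sim\mu$, then $y$ has distribution exactly $\nu$, and $\E\norm{x-y}^p\le(1+\eps)\opt$.
\end{enumerate}
\end{theorem}

For the Euclidean norm and $p=1$ we get $n=O(kd^3/\eps^2+kd\log\Delta)$. Many succinct models have an efficient box oracle, and for them the theorem gives a fully polynomial randomized approximation scheme (\textbf{FPRAS}). This is an algorithm that has relative error at most $\eps$ with probability $1-\delta$, in time polynomial in the input length, $1/\eps$ and $\log(1/\delta)$. In the next two theorems $p$ is rational and the norm is $\ell_q$, for a fixed rational $q\ge1$ or $q=\infty$.

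\begin{theorem}\label{thm:fpras}
There is an FPRAS for $W_p(\mu,\nu)$ when $\nu$ is listed explicitly and $\mu$ is a product of finitely supported distributions, a discrete graphical model of bounded treewidth (hidden variables are allowed), the uniform distribution on the rows of an acyclic join, or a mixture of these. All numbers are rationals written in binary, and both $d$ and $k$ are part of the input.
\end{theorem}

For the second question, consider a family of succinctly described distributions on Boolean cubes $\{0,1\}^d$. Call it \textbf{self-reducible} if it is closed, in polynomial time, under conditioning on partial assignments of positive probability, and if these probabilities are rationals of polynomial bit length. A \textbf{stretched} member is obtained by multiplying each coordinate by a positive integer written in binary. This is the same as using a weighted norm.

\begin{theorem}\label{thm:iff}
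Consider a self-reducible family. There is an FPRAS for $W_p$ between its stretched members and explicit distributions if and only if the probabilities of partial assignments can be computed exactly in randomized polynomial time with bounded error. The ``only if'' direction needs just two atoms.
\end{theorem}

Thus exact box masses are the right resource, and approximate counting together with exact sampling does not suffice. Appendix~\ref{app:limits} shows three further limits. A linear number of queries in $k$ is necessary. Unless $NP\subseteq BPP$, we cannot give both distributions by box oracles, and we cannot run in time polynomial in $p$.

\head{Overview of Techniques:}
The natural regions for this problem are the weighted Voronoi cells of the atoms, but their masses are hard to compute. We use boxes instead. The algorithm gives every box its exact mass, and it uses sampling only to decide where that mass sits inside the box.

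\head{Choosing the Boxes:}
We want each box to be small compared with its distance from $Y$, because every unit of mass must travel at least that distance. The classical Whitney decomposition has this property but uses $2^{\Omega(d)}$ cubes around a single atom. We allow the diameter to exceed the distance by a factor $d$. A randomly shifted binary partition then needs only $O(kd\log\Delta)$ boxes.

\head{Bounding the Sampling Error:}
A sample places slightly too much mass near some atoms and too little near others. Correcting this by moving mass between atoms can cost far more than $\opt$. We show that the correction can be made inside the boxes. The proof compares a sample with one of twice the size. A feasible plan obeys only $k$ linear constraints, and these can be restored after a random halving by undoing a small part of the random choices.

\head{Paper Organization:}
Section~\ref{sec:warmup} illustrates the method on one and two atoms and proves the hardness direction of Theorem~\ref{thm:iff}. Section~\ref{sec:background} covers related work and the tools that we cite. Section~\ref{sec:boxes} constructs the boxes, and Section~\ref{sec:weights} builds the discrete instance and the coupling. Section~\ref{sec:analysis} bounds the error and completes the proof of Theorem~\ref{thm:main}. The remaining proofs are in the appendix.

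\section{Warm-up: Transporting to One and Two Atoms}
\label{sec:warmup}

We begin with some special cases for $p=1$. They are meant as motivation, and the later proofs do not depend on them.

\head{Why Independent Samples Fail:}
Let $\mu$ be the product distribution on $\{0,1\}^2$ whose first coordinate is a fair bit and whose second coordinate is $1$ with probability $\beta$. Let $\nu$ be uniform on $(0,0)$ and $(1,0)$. Then $\opt=\beta$. Among $n$ independent samples, the fraction with first coordinate $1$ typically differs from $1/2$ by about $1/\sqrt n$, and this excess must travel distance at least $1$. So we need $n=\Omega(\beta^{-2})$, which is exponential in the bit length of $\beta$. There are two separate difficulties. The event that creates the cost is rare, and the common events must balance almost perfectly.

\head{One Atom:}
Partition the grid into boxes $B$ of diameter at most $D_B$, and let $\Phi=\sum_B\mu(B)D_B$. Draw $n_B\ge N\mu(B)D_B/\Phi$ points from each box and let them share its mass equally. If $k=1$, the cost of the sample is a sum of independent terms with total mean $\opt$. A term from $B$ varies over an interval of length $\mu(B)D_B/n_B\le\Phi/N$. Hence the variance is at most $\Phi^2/N$. This handles rare events, provided that $\Phi$ is within a polynomial factor of $\opt$.

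\head{Two Atoms:}
Now take $2n$ points of equal weight in one box $B$, grouped in pairs, and a plan that sends each point to one of two atoms. Keep a random point of each pair and double its weight. Only pairs with different destinations change the load of an atom, and the net change is $O(\sqrt n)$ points in expectation. We can cancel it by letting $O(\sqrt n)$ of the kept points use the destination of their partner. Such a point pays at most $D_B$ more than its partner would have paid, however far apart the atoms are. Section~\ref{sec:analysis} carries out this repair for $k$ atoms and for all boxes at once.

\subsection{Hardness Without Exact Box Masses}
\label{sec:hard}

We now prove the ``only if'' direction of Theorem~\ref{thm:iff}. By the chain rule and closure under conditioning, it is enough to compute $\theta=\Pr_{x\sim\mu}[x_i=1]$ exactly, for a member $\mu$ and a coordinate $i$. Stretch coordinate $i$ by $\lambda$. Let $W(t)$ be the distance from the stretched distribution to the one with mass $1-t$ at the origin and mass $t$ at $\lambda e_i$. Then
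\[
\lambda|\theta-t|^{1/p}\;\le\;W(t)\;\le\;\lambda|\theta-t|^{1/p}+d .
\]
The lower bound holds because every coupling disagrees in coordinate $i$ with probability at least $|\theta-t|$. For the upper bound, first set all other coordinates to zero, which moves each point by at most $d$, and then apply the triangle inequality for $W_p$.

We maintain an interval $[a,b]$ containing $\theta$, starting from $[0,1]$. Let $\lambda=\lceil Cd/(b-a)\rceil$, where $C$ is an integer with $4^{-1/p}+1/C\le2^{-1/p}$. Put $M=\lambda(b-a)^{1/p}$, so that $M\ge Cd$. If $\theta$ lies in the first quarter of the interval, then $W(a)\le2^{-1/p}M$ and $W(b)\ge(3/4)^{1/p}M$. Estimates with a small enough constant relative error therefore satisfy $\tilde W(a)<\tilde W(b)$. Symmetrically, $\tilde W(a)>\tilde W(b)$ if $\theta$ lies in the last quarter. So we can discard the first quarter when $\tilde W(a)\ge\tilde W(b)$, and the last quarter otherwise.

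Each step adds two bits to the endpoints. If the denominator of $\theta$ is at most $2^m$, then after $O(m)$ steps the interval is shorter than $2^{-2m-1}$, and continued fractions recover $\theta$. A union bound over the polynomially many calls to the FPRAS finishes the proof. \hfill$\Box$

\medskip
For example, let $\mu$ be uniform on the satisfying assignments of a DNF formula. This family is self-reducible, and it allows exact sampling and approximate counting \cite{KLM}. The probability of one satisfying assignment determines the number of solutions, so an FPRAS for its stretched members would solve a $\#P$-hard problem.

\section{Related Work and Background}
\label{sec:background}

\head{Related Work on Optimal Transport:}
The connection between semi-discrete transport and weighted Voronoi diagrams goes back to \cite{AHA}. Algorithms that build these diagrams reach high accuracy in time $k^{O(d)}\log(1/\eps)$ \cite{ARSY}. High accuracy is $\#P$-hard in unbounded dimension, for both continuous and discrete product distributions \cite{TSK,TSKN}. Stochastic gradient methods \cite{GCPB} avoid the dependence on dimension, and so does the empirical estimator, whose error is $O(\sqrt{k/n})$ for costs in $[0,1]$ \cite{HSM}. These guarantees are additive. For total variation distance, an FPRAS is known for product distributions \cite{FGJW} and, through a reduction to exact inference, for Bayes nets of small treewidth on a common graph \cite{BGM}.

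\head{Related Work on Coresets:}
Sampling within regions while preserving their masses was introduced for clustering by Chen \cite{Chen}, and it was extended to capacitated clustering in \cite{CL,BCJ,HLLW}. Prabhu, Schwiegelshohn, Shyam and Waingarten \cite{PSSW} allocate samples in proportion to mass times radius, as we do. For capacitated $k$-median in finite metrics they obtain coresets of size nearly linear in $k$; see also \cite{Price}. Our Theorem~\ref{thm:sample} is a statement of this kind for one fixed $\nu$. We prove it directly because we need a bound in expectation, for every $p$ and for arbitrary regions. The coreset algorithms above read the entire point set to form their regions, which is not possible in our setting.

\head{Related Work on Boxes and Couplings:}
Moseley, Pruhs, Samadian and Wang \cite{MPSW} approximate the distance from the rows of a join to $k$ centers by a laminar family of boxes, and they show that counting the rows in a Voronoi cell is hard. We use their observation that restricting a join to a box amounts to deleting rows from its tables. The fact that few cells of a randomly shifted grid are close to $k$ given points is used for streaming clustering by Braverman, Frahling, Lang, Sohler and Yang \cite{BFLSY}. Lemma~\ref{lem:boxes} adapts that argument. Our coupling hides the input among fresh samples. This is the replica device of Hartline, Kleinberg and Malekian \cite{HKM}, which also underlies expected batch transport plans \cite{BDN}.

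\head{Building Blocks:}
Besides linear programming duality, the analysis needs one standard fact about empirical processes. Here and below, $\sigma$ is a vector of independent uniform signs.

\begin{lemma}[{\cite[Corollary 2.2.8 and Theorem 2.6.4]{VW}}]\label{lem:vc}
There is an absolute constant $C_0$ with the following property. If $\mathcal A$ is a family of subsets of a finite set $S$ that contains $\emptyset$ and has VC dimension at most $m\ge1$, then for every $a\in\R^S$,
\[
\E\max_{A\in\mathcal A}\Big|\sum_{s\in A}a_s\sigma_s\Big|\le C_0\sqrt m\,\norm{a}_2 .
\]
\end{lemma}

This is Dudley's entropy integral, combined with the covering bound for VC classes under the probability measure that gives $s$ the mass $a_s^2/\norm{a}_2^2$. We apply it to the sets $\{s:z_s>0\}$, where $z$ ranges over a subspace of dimension $m$. This family has VC dimension at most $m$. Indeed, any $m+1$ indices support a vector $\xi$ that is orthogonal to the subspace and has a positive entry. If, on these indices, $z$ were positive exactly where $\xi$ is, we would get $\langle\xi,z\rangle>0$.

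\section{The Box Decomposition}
\label{sec:boxes}

This section has two parts. Section~\ref{sec:construction} partitions the grid using only the positions of the atoms. Section~\ref{sec:boxsampling} uses the oracle to sample inside a box. Boxes are regarded as sets of integer points, and $\dist_\infty$ and $\diam_\infty$ refer to the $\ell_\infty$ norm.

\subsection{Box Construction}
\label{sec:construction}

\head{Algorithm Description:}
Let $\Delta=2^h$ and choose a shift $v$ uniformly from $G$. The root box is $\prod_i\{-v_i,\dots,2\Delta-1-v_i\}$, which contains $G$. Boxes are split into equal halves, cycling through the coordinates. A box at depth $ad+b$, with $0\le b<d$, has \textbf{scale} $L=2\Delta/2^a$. Its first $b$ sides contain $L/2$ integers and its other sides contain $L$ integers. A box of scale $1$ is a single point.

An atom $y$ is \textbf{near} a box $B$ of scale $L$ if $L\ge2$ and $\dist_\infty(y,B)<L/d$. Starting from the root, the algorithm does the following.
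\begin{itemize}
\item If some atom is near the current box, split the box and recurse on both halves. Otherwise make it a leaf.
\item If more than $2e^4kd(h+1)$ near pairs $(y,B)$ have been found, restart with a new shift.
\item At the end, intersect each leaf with $G$ and return the nonempty intersections.
\end{itemize}

\begin{lemma}\label{lem:boxes}
The algorithm runs in expected time $O(kd^2\log\Delta)$. It returns a partition of $G$ into $O(kd\log\Delta)$ boxes, each of which satisfies $\diam_\infty(B)\le d\cdot\dist_\infty(B,Y)$.
\end{lemma}

\begin{proof}
A leaf of scale $1$ has diameter zero. A leaf of scale $L\ge2$ has diameter less than $L$, and it is at distance at least $L/d$ from every atom. Intersecting with $G$ preserves the inequality.

To count the boxes, fix an atom $y$ and a depth with scale $L\ge2$, and consider all boxes of that depth in the complete tree. They are the products of intervals taken from one partition per coordinate. Let $I_i$ be the set of integers at distance less than $L/d$ from the $i$th coordinate of $y$. Let $Z_i$ be the number of intervals in coordinate $i$ that meet $I_i$. Exactly $\prod_iZ_i$ boxes are near $y$, and $Z_i$ depends only on $v_i$.

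The intervals in coordinate $i$ have a common length $L'\in\{L,L/2\}$. If $L'=2\Delta$, then $Z_i\le1$. Otherwise $L'$ divides $\Delta$, so $v_i$ is uniform modulo $L'$, and two consecutive integers are separated by a cut with probability at most $1/L'$. The set $I_i$ contains fewer than $2L/d$ consecutive pairs. Hence $\E Z_i\le1+4/d$, and independence gives $\E\prod_iZ_i\le e^4$.

There are $d(h+1)$ depths with $L\ge2$. The expected number of near pairs is thus at most $e^4kd(h+1)$, and each attempt succeeds with probability at least $1/2$. Every split box belongs to a near pair, which bounds the number of leaves. Finally, an atom that is near a box is also near its parent. We can therefore pass the lists of near atoms down the tree, spending $O(d)$ time per near pair.
\end{proof}

Query the mass of each box, and let $\cB$ be the collection of boxes with positive mass. Define
\[
D_B=\kappa\cdot\diam_\infty(B)\qquad\text{and}\qquad\Phi=\sum_{B\in\cB}\mu(B)D_B^p .
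\]
Any two points of $B$ are at distance at most $D_B$. The next lemma shows that these diameters can be charged to the optimal cost.

\begin{lemma}\label{lem:phi}
$\Phi\le(\kappa d)^p\,\opt$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:boxes}, $D_B\le\kappa d\min_j\norm{x-y_j}$ for every $x\in B$. Hence $\Phi\le(\kappa d)^p\,\E_{x\sim\mu}\min_j\norm{x-y_j}^p$. This expectation is at most the cost of any coupling.
\end{proof}

\subsection{Sampling}
\label{sec:boxsampling}

To draw a point from $\mu$ conditioned on $B$, halve a side of $B$ that has more than one integer. Query the mass of one half, and move into a half with probability proportional to its mass. Repeat until a single point remains. The probabilities telescope to $\mu(x)/\mu(B)$. One sample takes at most $d\log_2\Delta$ queries and $O(d^2\log\Delta)$ time.

\section{Weighting the Samples}
\label{sec:weights}

We now turn the boxes into a discrete instance. If $\Phi=0$, every box in $\cB$ is a single point and the queries have revealed $\mu$ itself. So assume that $\Phi>0$.

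\head{Algorithm for Computing the Discrete Instance:}
The algorithm has a parameter $N$, which is set in Section~\ref{sec:finish}.
\begin{itemize}
\item Give each box $B\in\cB$ a number $n_B=\max\{1,\lceil N\mu(B)D_B^p/\Phi\rceil\}$ of \textbf{slots}. Let $S$ be the set of all slots, so $|S|\le N+|\cB|$.
\item For each slot $s$ of $B$, set $w_s=\mu(B)/n_B$ and $D_s=D_B$. Independently draw $x_s$ from $\mu$ conditioned on $B$.
\item Output $\hat\mu=\sum_sw_s\delta_{x_s}$, where $\delta_x$ is the unit mass at $x$.
\end{itemize}
With $\tau=\Phi/N$, the slots satisfy
\begin{equation}\label{eq:slots}
\sum_sw_sD_s^p=\Phi\qquad\text{and}\qquad w_sD_s^p\le\tau\quad\text{for all }s .
\end{equation}
The following theorem is proved in Section~\ref{sec:analysis}. It holds for any fixed partition with diameter bounds $D_B$, and for any slot counts that satisfy \eqref{eq:slots}.

\begin{theorem}\label{thm:sample}
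There is a constant $C_p$ such that, whenever $\eta=C_p(k/N)^{1/r}$ is at most $1$,
\[
\E\,|\OT(\hat\mu)-\opt|\le\eta\,(\opt+\Phi).
\]
\end{theorem}

\head{Algorithm for Sampling the Coupling:}
Given a point $x$ in the support of $\mu$, do the following.
\begin{itemize}
\item Choose a uniformly random slot $s^*$ of the box that contains $x$, and set $x_{s^*}=x$. Fill all other slots with fresh samples as above.
\item Compute an optimal plan $\pi$ from the weighted list $(x_s)_{s\in S}$ to $\nu$. The solver is not told $s^*$.
\item Return $y=y_j$ with probability $\pi(s^*,j)/w_{s^*}$.
\end{itemize}

\begin{lemma}\label{lem:coupling}
If $x\sim\mu$, then $y\sim\nu$ and $\E\norm{x-y}^p=\E\,\OT(\hat\mu)$.
\end{lemma}

\begin{proof}
Let $B_s$ be the box of slot $s$. For a slot $s$ and a list $z$ with $z_{s'}\in B_{s'}$ for all $s'$, the probability that $s^*=s$ and the list equals $z$ is
\[
\frac{\mu(z_s)}{n_{B_s}}\prod_{s'\ne s}\frac{\mu(z_{s'})}{\mu(B_{s'})}=w_s\prod_{s'}\frac{\mu(z_{s'})}{\mu(B_{s'})}.
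\]
So the list has the same distribution as the one that defines $\hat\mu$. Moreover, $s^*$ is independent of the list and equals $s$ with probability $w_s$. Conditioned on the list and on $\pi$, the pair $(s^*,j)$ therefore has distribution $\pi$. Its second marginal is $\nu$, and its expected cost is the optimal cost of the list.
\end{proof}

\section{Analysis of the Weighting Algorithm}
\label{sec:analysis}

This section proves Theorem~\ref{thm:sample} in four parts. Section~\ref{sec:rounding} shows that random signs can be made to satisfy $k$ linear constraints at small cost. Section~\ref{sec:halving} uses this to show that discarding half of a sample barely raises its transport cost. Section~\ref{sec:upper} applies the halving step repeatedly to bound $\E\,\OT(\hat\mu)$. Section~\ref{sec:finish} adds a lower bound from duality and completes the proof of Theorem~\ref{thm:main}.

\subsection{Restoring Linear Constraints}
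\label{sec:rounding}

\begin{lemma}\label{lem:round}
Let $U\subseteq\R^S$ be a subspace of dimension at most $k$, and let $P=U^\perp\cap[-1,1]^S$. For every nonnegative $a\in\R^S$,
\[
\E\min_{t\in P}\sum_sa_s(1-\sigma_st_s)\le3C_0\sqrt k\,\norm{a}_2 .
\]
\end{lemma}

\begin{proof}
Linear programming duality gives
\[
\max_{t\in P}\sum_sa_s\sigma_st_s=\min_{u\in U}\sum_s|a_s\sigma_s-u_s| .
\]
Let $\varphi_s(z)$ be the point of $[-a_s,a_s]$ closest to $z$. Checking the cases $z<-a_s$, $|z|\le a_s$ and $z>a_s$ shows that $|a_s-z|\ge a_s-\varphi_s(z)$. Since $\varphi_s$ is odd, $|a_s\sigma_s-u_s|=|a_s-\sigma_su_s|\ge a_s-\sigma_s\varphi_s(u_s)$. Therefore
\[
\min_{t\in P}\sum_sa_s(1-\sigma_st_s)\le\sup_{u\in U}\sum_s\sigma_s\varphi_s(u_s).
\]
Now write
\[
\varphi_s(u_s)=a_s\int_0^1\big(\mathbf 1[u_s-\theta a_s>0]-\mathbf 1[-u_s-\theta a_s>0]\big)\,d\theta .
\]
Let $\mathcal A$ consist of the sets $\{s:z_s>0\}$ with $z$ in the span of $U$ and $a$. For each $\theta$, both indicators define members of $\mathcal A$. So the supremum is at most $2\max_{A\in\mathcal A}|\sum_{s\in A}a_s\sigma_s|$. The VC dimension of $\mathcal A$ is at most $k+1$. Lemma~\ref{lem:vc} and $2\sqrt{k+1}\le3\sqrt k$ give the claim.
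\end{proof}

\subsection{Halving a Sample}
\label{sec:halving}

We describe a transport plan by giving each source point a \textbf{row}, which is a probability vector $\rho$ over the atoms. Sending one unit of mass from $x$ along $\rho$ costs $c(x,\rho)=\sum_j\rho_j\norm{x-y_j}^p$. We first bound the price of using the row of a nearby point. Let $K=p2^{p-1}$.

\begin{lemma}\label{lem:swap}
Suppose that $\norm{x-x'}\le D$, that $w>0$ and $wD^p\le\tau$, and that $v\ge w\,(c(x,\rho)+D^p)$. Then
\[
w\,\big(c(x',\rho)-c(x,\rho)\big)\le K\tau^{1/r}v^{1-1/r}.
\]
\end{lemma}

\begin{proof}
We may assume that $D>0$, and hence $v>0$. Let $R=c(x,\rho)^{1/p}$. By Minkowski's inequality, $c(x',\rho)\le(R+D)^p\le R^p+pD(R+D)^{p-1}$. Both $wR^p$ and $wD^p$ are at most $v$, so
\[
w\,pD(R+D)^{p-1}\le K(wD^p)^{1/p}v^{1-1/p}=Kv\,(wD^p/v)^{1/p}\le Kv\,(wD^p/v)^{1/r}.
\]
The last step uses $wD^p/v\le1$ and $r\ge p$. Now apply $wD^p\le\tau$.
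\end{proof}

The next lemma is the core of the analysis. Its error term does not involve the distances between the atoms.

\begin{lemma}\label{lem:halve}
Let positive weights $w_s$ sum to $1$ and satisfy \eqref{eq:slots}. For each $s$, let $x_s^+$ and $x_s^-$ be points at distance at most $D_s$. Put
\[
\alpha=\sum_s\frac{w_s}2\big(\delta_{x_s^+}+\delta_{x_s^-}\big)\qquad\text{and}\qquad\alpha_\sigma=\sum_sw_s\delta_{x_s^{\sigma_s}} .
\]
Then, with $K_1=(2+3C_0)K$,
\[
\OT(\alpha)\le\E\,\OT(\alpha_\sigma)\le\OT(\alpha)+K_1(k\tau)^{1/r}\big(\OT(\alpha)+\Phi\big)^{1-1/r}.
\]
\end{lemma}

\begin{proof}
The first inequality holds because $\OT$ is convex and $\E\,\alpha_\sigma=\alpha$.

For the second, take an optimal plan for $\alpha$, with rows $\rho_s^\pm$ and costs $c_s^\pm=c(x_s^\pm,\rho_s^\pm)$. Let $P$ be the set of $t\in[-1,1]^S$ such that
\begin{equation}\label{eq:constraints}
\sum_sw_st_s(\rho_s^+-\rho_s^-)=0\qquad\text{and}\qquad\sum_sw_st_s(c_s^+-c_s^-)=0 .
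\end{equation}
The entries of $\rho_s^+-\rho_s^-$ sum to zero, so the first condition amounts to at most $k-1$ equations. Thus $P=U^\perp\cap[-1,1]^S$ for a subspace $U$ of dimension at most $k$, which does not depend on $\sigma$. Define
\[
v_s=w_s(c_s^++c_s^-+D_s^p),\qquad V=\sum_sv_s=2\,\OT(\alpha)+\Phi,\qquad a_s=K\tau^{1/r}v_s^{1-1/r}.
\]

Given $\sigma$ and $t\in P$, send the mass at $x_s^{\sigma_s}$ along the row $\frac{1+t_s}2\rho_s^++\frac{1-t_s}2\rho_s^-$. By the first condition in \eqref{eq:constraints}, the atoms receive $\sum_s\frac{w_s}2(\rho_s^++\rho_s^-)=\nu$. So this is a plan for $\alpha_\sigma$.

If the mass sent along $\rho_s^\pm$ started at $x_s^\pm$, the plan would cost $\sum_sw_s(\frac{1+t_s}2c_s^++\frac{1-t_s}2c_s^-)$. By the second condition in \eqref{eq:constraints}, this equals $\OT(\alpha)$. In fact, a fraction $(1-\sigma_st_s)/2$ of slot $s$ starts at the other point of the pair. Lemma~\ref{lem:swap} bounds the extra cost, and we obtain
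\begin{equation}\label{eq:repair}
\OT(\alpha_\sigma)\le\OT(\alpha)+\frac12\min_{t\in P}\sum_sa_s(1-\sigma_st_s).
\end{equation}

Let $H=\{s:v_s>V/k\}$, so that $|H|\le k$. For any $t$, H\"older's inequality shows that the slots in $H$ add at most
\[
\sum_{s\in H}a_s\le K(k\tau)^{1/r}V^{1-1/r}
\]
to the right side of \eqref{eq:repair}. Let $a'$ agree with $a$ outside $H$ and vanish on $H$. Since $r\ge2$,
\[
k\norm{a'}_2^2=kK^2\tau^{2/r}\sum_{s\notin H}v_s\cdot v_s^{1-2/r}\le kK^2\tau^{2/r}V(V/k)^{1-2/r}=\big(K(k\tau)^{1/r}V^{1-1/r}\big)^2 .
\]
Apply Lemma~\ref{lem:round} to $a'$. The expected error in \eqref{eq:repair} is then at most $(1+\frac32C_0)K(k\tau)^{1/r}V^{1-1/r}$. The lemma follows from $V\le2(\OT(\alpha)+\Phi)$.
\end{proof}

\subsection{Bounding the Expected Cost}
\label{sec:upper}

\begin{lemma}\label{lem:upper}
Let $K_2=K_1/(1-2^{-1/r})$ and $\gamma=K_2(k/N)^{1/r}$. If $\gamma\le1/2$, then
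\[
\E\,\OT(\hat\mu)-\opt\le2\gamma\,(\opt+\Phi).
\]
\end{lemma}

\begin{proof}
For $m\ge0$, let $\mu_m$ be sampled like $\hat\mu$ but with $2^mn_B$ slots in each box $B$. Its slots satisfy \eqref{eq:slots} with $\tau/2^m$ in place of $\tau$. Let $A_m=\E\,\OT(\mu_m)$, so that $A_0=\E\,\OT(\hat\mu)$.

Pair the slots of $\mu_{m+1}$ within each box in a fixed way. Keeping a random point of each pair and doubling its weight gives a sample distributed as $\mu_m$. Apply Lemma~\ref{lem:halve} conditioned on $\mu_{m+1}$, and then use Jensen's inequality. This gives $A_{m+1}\le A_m$ and
\[
A_m-A_{m+1}\le K_1(k\tau/2^m)^{1/r}(A_{m+1}+\Phi)^{1-1/r}\le K_1(k\tau/2^m)^{1/r}(A_0+\Phi)^{1-1/r}.
\]
The support of $\mu$ is finite, so $\mu_m$ converges to $\mu$ in expected total variation distance. On a fixed finite support, $\OT$ is Lipschitz with respect to total variation. Hence $A_m\to\opt$. Summing over $m$ and using $\tau\le(A_0+\Phi)/N$, we get
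\[
A_0-\opt\le\gamma\,(A_0+\Phi)=\gamma\,(A_0-\opt)+\gamma\,(\opt+\Phi).
\]
Rearranging proves the lemma.
\end{proof}

\subsection{Comparing the Sample Cost to Optimal}
\label{sec:finish}

It remains to show that the sample is rarely much cheaper than $\mu$. Fix an optimal plan for $\mu$, with rows $\rho_x$, and an optimal dual solution $(f,g)$. Thus $f(x)+g_j\le\norm{x-y_j}^p$ for all $j$ and all $x$ in the support of $\mu$, with equality whenever $\rho_x$ is positive at $j$. Define
\[
Z=\sum_sw_sf(x_s)+\sum_j\nu_jg_j .
\]
Weak duality gives $Z\le\OT(\hat\mu)$. Since $\E\,\hat\mu=\mu$, strong duality gives $\E Z=\opt$.

\begin{lemma}\label{lem:lower}
$\E\,|Z-\opt|\le2KN^{-1/r}(\opt+\Phi)$.
\end{lemma}

\begin{proof}
Let $(x_s')$ be an independent copy of the sample. Define
\[
b_s=w_s\big(f(x_s)-f(x_s')\big)\qquad\text{and}\qquad v_s=w_s\big(c(x_s,\rho_{x_s})+c(x_s',\rho_{x_s'})+D_s^p\big).
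\]
For any support points $x$ and $x'$ we have $f(x)=c(x,\rho_x)-\langle g,\rho_x\rangle$ and $f(x')\le c(x',\rho_x)-\langle g,\rho_x\rangle$. Applying Lemma~\ref{lem:swap} in both directions therefore gives $|b_s|\le K\tau^{1/r}v_s^{1-1/r}$.

The variables $b_s$ are independent and symmetric, so
\[
\E\,|Z-\E Z|\le\E\Big|\sum_sb_s\Big|=\E\Big|\sum_s\sigma_sb_s\Big|\le\E\Big(\sum_sb_s^2\Big)^{1/2}\le K\tau^{1/r}\,\E\Big(\sum_sv_s\Big)^{1-1/r}.
\]
The last step uses $2-2/r\ge1$. Finally, $\E\sum_sv_s=2\,\opt+\Phi$ and $\tau\le(\opt+\Phi)/N$. Jensen's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sample}]
Let $C_p=2K_2+2K$. Then $\eta\le1$ implies $\gamma\le1/2$. Because $\OT(\hat\mu)\ge Z$ and $\E Z=\opt$,
\[
\E\,|\OT(\hat\mu)-\opt|\le\E\,[\OT(\hat\mu)-Z]+\E\,|Z-\opt|=\big(\E\,\OT(\hat\mu)-\opt\big)+\E\,|Z-\opt| .
\]
By Lemmas~\ref{lem:upper} and~\ref{lem:lower}, this is at most $\eta(\opt+\Phi)$.
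\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $N=\lceil k\,(2C_p(\kappa d)^p/\eps)^r\rceil$, so that $\eta\le\eps/(2(\kappa d)^p)$. For every partition returned in Lemma~\ref{lem:boxes}, Lemma~\ref{lem:phi} gives $\opt+\Phi\le2(\kappa d)^p\,\opt$. Theorem~\ref{thm:sample} then bounds the expected error by $\eps\cdot\opt$. There are at most $N+O(kd\log\Delta)$ slots, and the bounds on queries and time follow from Lemma~\ref{lem:boxes} and Section~\ref{sec:boxsampling}. This proves part A. Part B follows from part A and Lemma~\ref{lem:coupling}.
\end{proof}

\appendix

\section{Omitted Proofs}
\label{app:omitted}

\begin{proof}[Proof of Theorem~\ref{thm:fpras}]
Each coordinate of $\mu$ takes finitely many rational values, which appear in the input. Scale both distributions by a common denominator of these values and translate them. This places $\mu$ on a grid $G$ with $\log\Delta$ polynomial in the input length.

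Box masses can be computed exactly in polynomial time. For a product distribution, multiply the masses of the intervals. For a graphical model, remove the values outside the box and run variable elimination \cite{Dechter}. For an acyclic join, delete the table rows that violate the box and count the rows of the remaining join \cite{MPSW}. For a mixture, average over the components.

We next check that Theorem~\ref{thm:main} can be implemented with rational arithmetic. The slot counts only need to satisfy \eqref{eq:slots}. So they may be computed from upper estimates of $N\mu(B)D_B^p/\Phi$ that are accurate within a factor $2$, which at most doubles their total. The weights and the sampling probabilities are rationals of polynomial length, and each random draw can be made exactly with fair coins in expected polynomial time. Replace each cost $\norm{x_s-y_j}^p$ by a rational within a factor $1+\eps$ of it. This changes the cost of every plan by at most that factor. The resulting transport problem is solved exactly in polynomial time \cite{Orlin}.

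By Markov's inequality, $\OT(\hat\mu)$ lies in $(1\pm4\eps)\opt$ with probability at least $3/4$. Stopping the algorithm after $20$ times its expected running time lowers this probability by at most $1/20$. Take the median of $O(\log(1/\delta))$ runs, approximate its $p$th root, and rescale $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iff}]
The ``only if'' direction was proved in Section~\ref{sec:hard}. For the converse, the mass of a box under a stretched member is either zero or the probability of a partial assignment. After amplification, the assumed algorithm answers all of the polynomially many queries correctly with high probability. The proof of Theorem~\ref{thm:fpras} then applies.
\end{proof}

\section{Continuous Distributions}
\label{app:continuous}

\begin{corollary}
Let $\mu\ne\nu$ be a Borel probability measure on $[0,1)^d$ with an oracle for half-open boxes, and let $W=W_p(\mu,\nu)$. With probability $1-\delta$, we can estimate $W$ within a factor $1\pm\eps$ and prepare a sampler for a coupling of cost at most $(1+\eps)W^p$, using
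\[
k\,\eps^{-r}\cdot\mathrm{poly}\big(d,\kappa,\log(2+1/(\eps W)),\log(1/\delta)\big)
\]
queries and polynomial time. Each use of the sampler obeys the same bounds, and its marginals are exact.
\end{corollary}

\begin{proof}
Let $\mu^\Delta$ be the distribution of $\lfloor\Delta x\rfloor/\Delta$ for $x\sim\mu$. It lives on a scaled grid, and each of its box queries is one query to $\mu$. Rounding moves every point by at most $\kappa/\Delta$. So if $\kappa/\Delta\le\eps W$, then $W_p(\mu^\Delta,\nu)\in(1\pm\eps)W$, and Theorem~\ref{thm:main} for $\mu^\Delta$ gives the estimate. For the coupling, round $x$ and apply part B of the theorem. The output has distribution $\nu$, and Minkowski's inequality gives $(\E\norm{x-y}^p)^{1/p}\le(1+O(\eps))W$.

To find a suitable $\Delta$, try $\Delta=2^{2^i}$ for $i=1,2,\dots$. In round $i$, estimate $W_p(\mu^\Delta,\nu)$ within a factor $2$, with failure probability $\delta/2^{i+1}$. Stop when the estimate is at least $4\kappa/(\eps\Delta)$. Suppose that no round fails. When the search stops, $W\ge2\kappa/(\eps\Delta)-\kappa/\Delta\ge\kappa/(\eps\Delta)$, as required. It stops at the latest when $W\ge9\kappa/(\eps\Delta)$, so $\log\Delta=O(\log(2+\kappa/(\eps W)))$. Rescaling $\eps$ completes the proof.
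\end{proof}

\section{Hardness of Stronger Guarantees}
\label{app:limits}

\begin{theorem}
The following hold for the $\ell_1$ norm.
\begin{enumerate}[A.]
\item Approximating $W_p(\mu,\nu)$ within any finite factor, with probability $2/3$, takes $\Omega(k)$ box queries in expectation, even for $d=1$.
\item If both distributions have polynomial-time box oracles but neither is listed explicitly, it is $NP$-hard to approximate $W_p$ within any constant factor.
\item Unless $NP\subseteq BPP$, no approximation scheme in the box oracle model runs in time polynomial in $d$, $1/\eps$ and $p$, even for $k=1$ and $\Delta=2$.
\end{enumerate}
\end{theorem}

\begin{proof}
For part A, let $k$ be even and let $\nu$ be uniform on $\{0,\dots,k-1\}$. For $0\le j<k/2$, obtain $\mu_j$ from $\nu$ by moving the mass at $2j+1$ to $2j$. The algorithm must output zero on $\mu=\nu$ and a positive number on $\mu=\mu_j$. The two runs agree until some query contains exactly one of $2j$ and $2j+1$. So the run on $\nu$ makes such a query with probability at least $1/3$, for each $j$. An interval separates at most two of these pairs. Hence the expected number of queries is at least $k/12$.

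For the other parts, let $\mathcal C\subseteq\{0,1\}^d$ be a binary linear code given by a generator matrix. Let $z\in\{0,1\}^d$, and let $m$ be the Hamming distance from $z$ to $\mathcal C$. It is $NP$-hard to approximate $m$ within any constant factor \cite{ABSS}. Gaussian elimination provides a box oracle for the uniform distribution on any coset of $\mathcal C$.

For part B, take the uniform distributions on $\mathcal C$ and on $\mathcal C\oplus z$. Every point of the first set is at distance at least $m$ from every point of the second. Adding a minimum-weight vector of $\mathcal C\oplus z$ is a bijection between the sets that moves each point by exactly $m$. So $W_p=m$.

For part C, let $\mu$ be uniform on $\mathcal C$ and let the single atom be the complement of $z$. The farthest codeword from this atom is at distance $d-m$ and has mass at least $2^{-d}$. Therefore $2^{-d/p}(d-m)\le W_p\le d-m$. For $p=4d^2$ this puts $W_p$ within $1/4$ of $d-m$. An estimate with relative error $1/(8d)$ then determines $m$.
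\end{proof}

\end{document}
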